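\documentclass{article}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{theorem}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{them}[prop]{Theorem}

\theorembodyfont{\upshape}
\newtheorem{defn}[prop]{Definition}
\newtheorem{numex}[prop]{Example}

\newenvironment{pf}{\begin{trivlist}\item[]{\sc Proof.}}%
            {\nolinebreak $\Box$ \end{trivlist}}

\newcommand{\cc}{{\mathbb C}}
\newcommand{\qq}{{\mathbb Q}}
\newcommand{\rr}{{\mathbb R}}
\newcommand{\zz}{{\mathbb Z}}
\newcommand{\pp}{{\mathbb P}}
\renewcommand{\O}{{\cal O}}
\newcommand{\xX}{{\cal X}}
\newcommand{\nN}{{\cal N}}
\newcommand{\mM}{{\cal M}}
\newcommand{\pP}{{\cal P}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fr}{{\mathfrak r}}
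\newcommand{\fs}{{\mathfrak s}}
\newcommand{\del}{\partial}
\newcommand{\ol}{\overline}
\newcommand{\Def}{\mathop{\rm Def}\nolimits}
\newcommand{\Der}{\mathop{\rm Der}\nolimits}
\newcommand{\Hom}{\mathop{\rm Hom}\nolimits}
\newcommand{\End}{\mathop{\rm End}\nolimits}
\newcommand{\spec}{\mathop{\rm Spec}\nolimits}
\newcommand{\per}{\mathop{\rm per}\nolimits}

\title{{\bf \LARGE Deformation Spaces of Projective Manifolds\\
and the Rational Numbers}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\sloppy
\maketitle

\begin{abstract}
We prove that the deformation space of a complex projective manifold is of
finite type over $\zz$ as soon as it is algebraic. In particular, it never
has the singularity type $xy(y-x)(y-\pi x)=0$, which answers a question of
Vakil. No polarization is assumed to survive in the deformation. We also
prove finite type over $\zz$ without assuming algebraicity, for all
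projective manifolds of maximal Albanese dimension and for all compact
complex manifolds whose obstructed small deformations are Moishezon.
\end{abstract}

\tableofcontents

\newpage
\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

Our aim is to find out whether transcendental numbers can be essential in
the equations of the deformation space $\Def(X)$ of a complex projective
manifold $X$. By Vakil's theorem~\cite{Vak}, every singularity of finite
type over $\zz$ occurs as such a space, up to a smooth factor. Among the
questions raised in \cite[\S1]{Vak} about the converse are the following:

(i) Is there a projective manifold whose deformation space has the
singularity type
\begin{equation}\label{pi}
xy(y-x)(y-\pi x)=0\,?
\end{equation}

(ii) More generally, is there a projective manifold whose deformation space
is not of finite type over $\zz$?

Vakil expected the answer to (i) to be negative. If an ample line bundle on
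$X$ extends to the Kuranishi family, for example if $H^2(X,\O_X)=0$ or if
$\pm K_X$ is ample, then $\Def(X)$ has the singularity type of a Hilbert
scheme, and there is nothing to prove. In general, the nearby fibers are not
algebraic, and $\Def(X)$ is not a chart of any algebraic moduli problem.

We settle Question~(i), and we settle Question~(ii) for all algebraic
singularities:

\medskip\noindent{\bf Theorem A.}
{\em Let $X$ be a projective manifold, or any compact Moishezon space. If\/
$\Def(X)$ is algebraic, then it is of finite type over $\zz$. In particular,
it does not have the singularity type~{\rm(\ref{pi})}.}
\medskip

Together with Vakil's theorem, this determines exactly which algebraic
singularity types occur for projective manifolds. What remains of
Question~(ii) is whether $\Def(X)$ is always algebraic. We do not decide
this in general. We prove it in two cases, both of which allow non-algebraic
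deformations:

\medskip\noindent{\bf Theorem B.}
{\em Let $X$ be a compact complex manifold. If the fiber of the Kuranishi
family over every singular point of a representative of\/ $\Def(X)$ is
Moishezon, then $\Def(X)$ is of finite type over $\zz$.}

\medskip\noindent{\bf Theorem C.}
{\em The deformation space of every projective manifold of maximal Albanese
dimension is of finite type over $\zz$.}
\medskip

Theorem~C covers all manifolds obtained from abelian varieties by passing to
submanifolds, blow-ups and ramified covers, in any order. Its difficulty
lies in the small deformations which are at once obstructed and
non-algebraic. Vakil also asks Question~(i) for arbitrary compact complex
manifolds; we do not answer that version.

\subsubsection*{Overview of the proofs}

Although $X$ may have non-algebraic deformations, all its {\em
infinitesimal} deformations are algebraic. The notion of a proper flat
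algebraic space over an Artin ring does not refer to the $\cc$-algebra
structure of that ring. So we may perturb this structure by a derivation
$\del$ of the field $\cc$. Versality then extends $\del$ to the complete
local ring of $\Def(X)$. This already rules out~(\ref{pi}), to which no
derivation with $\del\pi\neq0$ extends.

To go further, we express the obstruction to being of finite type over $\zz$
as an element $\kappa$ of the tensor product of a coherent module and a flat
module. If $\kappa\neq0$, then there is an analytic subset through the base
point, at whose very general point some derivation of $\cc$ fails to extend.
Thus a question about a germ becomes a question about the individual nearby
fibers.

For Theorem~C we have to extend derivations at non-algebraic fibers $X_t$.
We show that certain translations of the Albanese torus lift locally to the
Kuranishi family. Regluing by these translations produces vector fields on
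the Kuranishi space, and their flows carry $t$ to a point with algebraic
fiber, without changing the germ.

The idea of detecting fields of definition by extending derivations of the
ground field is due to Buium~\cite{Bui}. The proof that $\kappa$ is the only
obstruction rests on Popescu's theorem~\cite{Pop} and on a lemma of
Zariski~\cite{Zar}. Regluing by translations, as a way to reach algebraic
manifolds, goes back to Kodaira~\cite{Kod}; see also~\cite{CHL}. That
blowing up a torus forces subtori to persist under deformation is the
principle of Voisin's examples~\cite{Voi}. Our use of jets is in the spirit
of the theorem of Campana and Fujiki, as explained in~\cite{PZ}.

\subsubsection*{Outline of the paper}

Section~\ref{sec.sing} collects the facts about singularities which we need.
It does not mention deformations. In Section~\ref{sec.def}, we extend
derivations to deformation spaces and deduce Theorems~A and~B
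(Theorems~\ref{thmA} and~\ref{thmB}, and Corollary~\ref{nopi}).
Section~\ref{sec.alb} treats manifolds of maximal Albanese dimension and
ends with the proof of Theorem~C (Theorem~\ref{thmC}).

\subsubsection*{Notation}

The letter $k$ stands for $\qq$ or $\cc$. A {\em complete local algebra} is
a non-zero quotient of some $\cc[[x_1,\ldots,x_n]]$. Complex spaces need not
be reduced, and compact manifolds are connected. Derivations are only
assumed $\qq$-linear, unless we say otherwise. For a $k$-algebra $P$, we
write $\Omega_{P/k}$ for the module of all K\"ahler differentials, without
any continuity condition. A property holds at the {\em very general} point
of an irreducible analytic set if it holds outside countably many proper
closed analytic subsets.

\section{Singularities of finite type}\label{sec.sing}

\subsection{Singularity types}

\begin{defn}
Two complete local algebras have the same {\bf singularity type} if they
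become isomorphic after adjoining finitely many power series variables to
each. A complete local algebra is {\bf of finite type over $k$} if it is
isomorphic to the complete local ring of $V\otimes_k\cc$ at a closed point,
for some $k$-scheme $V$ of finite type. For $k=\cc$ we also say {\bf
algebraic}. For $k=\qq$ we also say {\bf of finite type over $\zz$}, as we
can clear denominators.
\end{defn}

We apply these terms to analytic germs by passing to the complete local
ring. Nothing is lost, since formally isomorphic germs are
isomorphic~\cite{Art1}. Note that the closed point in the definition may
have transcendental coordinates.

\begin{lem}\label{smoothfactor}
The algebra $R$ is of finite type over $k$ if and only if $R[[z]]$ is.
\end{lem}
\begin{pf}
One implication is clear. Suppose that $R[[z]]$ is the complete local ring
of $V_\cc$ at $p$, where $V\subset{\mathbb A}^n_k$. The module of vector
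fields commutes with completion, so there is a holomorphic vector field
$\theta$ on $(V_\cc,p)$ with the same value at $p$ as $\del/\del z$. For
some coordinate, say $x_1$, the function $\theta x_1$ is a unit. Then $R\to
R[[z]]/(x_1-p_1)$ is an isomorphism. The flow of $\theta/\theta x_1$
identifies the germ of $V_\cc\cap\{x_1=p_1\}$ at $p$ with a germ of
$V_\cc\cap\{x_1=c\}$, for every $c$ close to $p_1$. Take $c\in\qq(i)$, with
minimal polynomial $\mu$ over $k$. Then $V_\cc\cap\{x_1=c\}$ is open in the
base change of the $k$-scheme $V\cap\{\mu(x_1)=0\}$.
\end{pf}

\subsection{The obstruction}

Let $P$ be the ring of formal or of convergent complex power series in
$x_1,\ldots,x_n$, with partial derivatives $\del_1,\ldots,\del_n$. Let
$R=P/I$, and let $f=(f_1,\ldots,f_r)\in P^r$ be a vector of generators of
$I$. Put
$$M=R^r\big/(R\,\del_1f+\ldots+R\,\del_nf)\,,$$
and let
$$\kappa_k\in M\otimes_P\Omega_{P/k}$$
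be the class of $(df_1,\ldots,df_r)$. By the universal property of
$\Omega_{P/k}$, the equation $\kappa_k=0$ is equivalent to the following
condition:

\smallskip
$(\ast)$ for every $R$-module $L$ and every $k$-derivation $\delta:P\to L$,
there exist $l_1,\ldots,l_n\in L$ such that $\delta$ and $\sum l_i\del_i$
agree on $I$.

\begin{lem}\label{invariance}
In the formal case, the vanishing of $\kappa_k$ depends only on the
isomorphism class of $R$.
\end{lem}
\begin{pf}
Condition $(\ast)$ does not involve $f$, and by the chain rule it does not
depend on the coordinates. Any two presentations of $R$ are related by
coordinate changes and by passing between $(P,I)$ and $(P',I')$, where
$P'=P[[y]]$ and $I'=(I,y)$. Suppose that $I$ satisfies $(\ast)$, and let
$\delta:P'\to L$ be given. Choose $l_i$ for the restriction of $\delta$ to
$P$. Then $\delta-\sum l_i\del_i-\delta(y)\del_y$ kills $I$ and $y$, hence
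$I'$. Conversely, if $I'$ satisfies $(\ast)$, we obtain $(\ast)$ for $I$ by
composing a given derivation with $P'\to P$, $y\mapsto0$.
\end{pf}

We use two known results. {\em Popescu's theorem}~\cite{Pop} implies that a
regular noetherian $k$-algebra is a filtered colimit of smooth $k$-algebras.
{\em Zariski's lemma}~\cite[Lemma~4]{Zar} says that if a complete local
algebra $A$ has a $\cc$-derivation $\theta$ with $\theta z=1$, for some $z$
in the maximal ideal, then $A\cong(A/zA)[[z]]$.

\begin{prop}\label{criterion}
A complete local algebra $R$ is of finite type over $k$ if and only if
$\kappa_k=0$.
\end{prop}
\begin{pf}
If $R$ is of finite type over $k$, we can take the $f_a$ to be polynomials
over $k$ in $y_i=x_i+p_i$, for some $p\in\cc^n$. Then
$df_a=\sum\del_if_a\,dy_i$, and so $\kappa_k=0$.

Now assume that $\kappa_k=0$. Write $P$ as a filtered colimit of smooth
$k$-algebras. Since K\"ahler differentials commute with filtered colimits,
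there is a member $B$ of this system and a lift $F\in B^r$ of $f$, such that
the class of $dF$ vanishes in $M\otimes_B\Omega_{B/k}$. Let
$\Theta=\Der_k(B,B)$. For every $B$-algebra $B'$ we have
$\Der_k(B,B')=\Theta\otimes_BB'$. Our choice of $B$ implies that
$$\theta F\in\sum_iP\,\del_if+IP^r\,,\qquad\text{for all $\theta\in\Theta$.}$$
The $B$-module $\Theta$ is finitely generated. So there is a later member
$B'$ of the system, whose image in $P$ contains $x_1,\ldots,x_n$, and there
are $\delta_i\in\Theta\otimes_BB'$ lifting the derivations $B\to P$ induced
by the $\del_i$, such that
\begin{equation}\label{generate}
\theta F\in\sum_iB'\,\delta_iF+(F)B'^r\,,\qquad\text{for all
$\theta\in\Theta$.}
\end{equation}

Let $\widetilde P$ be the completion of $B'\otimes_k\cc$ at the preimage of
the maximal ideal of $P$. It is regular and maps onto $P$. Hence we may
write $\widetilde P=\cc[[x_1,\ldots,x_n,z_1,\ldots,z_m]]$, with the map to
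$P$ given by $z\mapsto0$. Put $\widetilde R=\widetilde P/(F)$. This algebra
is of finite type over $k$.

Let $G$ be the image of the map $\Theta\otimes_B\widetilde P\to\widetilde
R^r$, $\theta\mapsto\theta F$. By (\ref{generate}), it is generated by the
$\delta_iF$. The derivations $\del/\del x_i$ and $\del/\del z_l$ of
$\widetilde P$ restrict to elements of $\Theta\otimes_B\widetilde P$, and
$\del/\del x_i$ is congruent to $\delta_i$ modulo $(z)$. By Nakayama's
lemma, the $\del F/\del x_i$ also generate $G$. As $\del F/\del z_l\in G$,
we get relations
$$\frac{\del F}{\del z_l}\equiv\sum_ia_{li}\frac{\del F}{\del x_i}
\pmod{(F)}\,.$$
Thus $\del/\del z_m-\sum a_{mi}\,\del/\del x_i$ induces a derivation of
$\widetilde R$, and Zariski's lemma gives $\widetilde R\cong(\widetilde
R/z_m\widetilde R)[[z_m]]$. The relations for $l<m$ persist when we set
$z_m=0$. By induction, $\widetilde R\cong R[[z_1,\ldots,z_m]]$, and
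Lemma~\ref{smoothfactor} applies.
\end{pf}

\subsection{Derivations of the ground field}

\begin{defn}
A complete local algebra $R$ has the {\bf extension property} if every
derivation $\del:\cc\to\cc$ extends to a derivation $R\to R$.
\end{defn}

This property depends only on the singularity type: we can extend from $R$
to $R[[z]]$ coefficient by coefficient, and $R$ is a retract of $R[[z]]$. We
write $\del_P$ for the derivation of $P=\cc[[x_1,\ldots,x_n]]$ which applies
$\del$ to the coefficients.

\begin{lem}\label{extend}
Let $R=P/I$, with maximal ideal $\fm$, and let $\del$ be a derivation of
$\cc$. The following are equivalent:

(i) $\del$ extends to a derivation $R\to R$,

(ii) $\del$ extends to a derivation $R\to R/\fm^N$, for every $N$,

(iii) the class of $\del_Pf$ in $M$ is zero.
\end{lem}
\begin{pf}
Clearly (i) implies (ii). Let $\delta$ be as in (ii), and let $a_i\in P$
lift $\delta(x_i)$. The derivations $P\to R/\fm^N$ induced by $\delta$ and
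by $\del_P+\sum a_i\del_i$ agree on polynomials and vanish on $(x)^{N+1}$,
so they are equal. Applying them to $f$, we see that the class of $\del_Pf$
lies in $\fm^NM$. So (ii) implies (iii), by Krull's intersection theorem.
Finally, (iii) means that some $\del_P+\sum a_i\del_i$ preserves $I$.
\end{pf}

\begin{prop}\label{descend}
A complete local algebra is of finite type over $\zz$ if and only if it is
algebraic and has the extension property.
\end{prop}
\begin{pf}
Contracting $\kappa_\qq$ with $\del_P$ gives the class of $\del_Pf$ in $M$.
So the conditions are necessary. Conversely, assume that they hold. Then
$\kappa_\cc=0$, and the exact sequence
$$P\otimes_\cc\Omega_{\cc/\qq}\longrightarrow\Omega_{P/\qq}
\longrightarrow\Omega_{P/\cc}\longrightarrow0$$
shows that $\kappa_\qq=\sum_jm_j\otimes dc_j$, for finitely many $m_j\in M$
and algebraically independent $c_j\in\cc$. Contract with $\del_P$, where
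$\del c_j=1$ and $\del c_l=0$, for $l\neq j$. By Lemma~\ref{extend}, we get
$m_j=0$. Hence $\kappa_\qq=0$.
\end{pf}

\begin{numex}\label{fourlines}
Let $f=xy(y-x)(y-\lambda x)$, with $\lambda$ transcendental, and choose
$\del$ with $\del\lambda=1$. Then $\del_Pf=-x^2y(y-x)$. If $\del$ extended
to $\cc[[x,y]]/(f)$, then comparing terms of degree four would give
$\del_Pf=\theta f$, for a linear vector field $\theta$. This vector field
would be tangent to the three lines $x=0$, $y=0$ and $y=x$, and hence a
multiple of the Euler field. But $\del_Pf$ is not a multiple of $f$. So the
extension property fails.
\end{numex}

\begin{numex}
The extension property alone does not imply algebraicity. Whitney's
germ~\cite{Whi}
$$xy(y-x)\big(y-(3+z)x\big)\big(y-(3+e^z)x\big)=0$$
is not algebraic, although its equation has rational Taylor coefficients.
\end{numex}

\subsubsection*{Nearby points}

Germs like Whitney's are detected by moving the base point.

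\begin{prop}\label{nearby}
Let $K$ be a complex space and $0\in K$ a point, such that $(K,0)$ is not of
finite type over $\zz$. Then there is an irreducible closed analytic subset
$S$ of an open neighbourhood of\/ $0$, with $0\in S$, such that $(K,t)$ does
not have the extension property for very general $t\in S$.
\end{prop}
\begin{pf}
Write $\O_{K,0}=P/I$, where $P=\cc\{x_1,\ldots,x_n\}$. The class
$\kappa=\kappa_\qq\in M\otimes\Omega_{P/\qq}$ is non-zero, because it maps
to the corresponding class of the completion. Let $N$ be the kernel of the
map $\Omega_{P/\qq}\to P^n$, which sends $dv$ to
$(\del_1v,\ldots,\del_nv)$. Then
$$\Omega_{P/\qq}=N\oplus P\,dx_1\oplus\ldots\oplus P\,dx_n\,,$$
and $\kappa\in M\otimes N$, by the definition of $M$. By Popescu's theorem,
$\Omega_{P/\qq}$ is flat over $P$, and hence so is $N$.

Choose $g\in P$ such that the annihilator of $g\kappa$ is a prime ideal
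$\fp$. Let $F$ be the fraction field of $P/\fp$, and $M'\subset M$ the
submodule of elements killed by $\fp$. By flatness, $g\kappa\in M'\otimes
N$. Choose $e_1,\ldots,e_m\in M'$ forming a basis of $M'\otimes F$. After
multiplying $g$ by an element outside $\fp$, we can write
\begin{equation}\label{expand}
g\kappa=\sum_je_j\otimes\eta_j\,,\qquad\eta_j\in N\,.
\end{equation}
No element outside $\fp$ kills $g\kappa$. So one of the $\eta_j$, say
$\eta_1=\sum_au_a\,dv_a$, is non-zero in $N\otimes F$.

We claim that $\eta_1$ has non-zero image in $\Omega_{F/\qq}$. The kernel of
$\Omega_{P/\qq}\otimes F\to\Omega_{F/\qq}$ is the image of $\fp/\fp^2\otimes
F$. The Jacobian map $\fp/\fp^2\otimes F\to F^n$ is injective, because the
germ defined by $\fp$ is generically smooth. Hence this kernel meets
$N\otimes F$ trivially, which proves the claim. Let $A\subset P/\fp$ be the
$\qq$-algebra generated by the $u_a$ and $v_a$. By the claim, the fraction
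field $F_0$ of $A$ has a derivation $\del_0$ with $\sum
u_a\del_0(v_a)\neq0$.

Now take a polydisc $\Delta$ around $0$, on which all these data are
defined. Thus $M$ and $\fp$ are the stalks of coherent sheaves $\mM$ and
$\pP$. By shrinking $\Delta$, we achieve that the $e_j$ define an injection
$(\O_\Delta/\pP)^m\to\mM$, and that (\ref{expand}) holds over the ring
$\O(\Delta)$. Let $S$ be the irreducible component through $0$ of the zero
set of $\pP$. Then $A$ is a countable ring of holomorphic functions on $S$.
So for very general $t\in S$, evaluation at $t$ embeds $F_0$ into $\cc$. For
such $t$, extend $\del_0$ to a derivation $\del$ of $\cc$. We have
\begin{equation}\label{nonzero}
\sum_au_a(t)\,\del\big(v_a(t)\big)\neq0\,.
\end{equation}

Let $\del_t:\O(\Delta)\to\widehat\O_{\Delta,t}$ apply $\del$ to the Taylor
coefficients at $t$, and contract (\ref{expand}) with $\del_t$. If $\del$
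extended to $\widehat\O_{K,t}$, the left hand side would become zero, by
Lemma~\ref{extend}. This would imply $\sum u_a\del_t(v_a)\in
\pP\widehat\O_{\Delta,t}$, contradicting~(\ref{nonzero}).
\end{pf}

\section{Deformation spaces}\label{sec.def}

\subsection{Extending derivations}

Every compact complex space $X$ has a semi-universal deformation
$\xX\to(K,0)$, its Kuranishi family \cite{Kur,Gra}, and $\Def(X)=(K,0)$.
This family is {\em versal}: given a closed embedding of germs $Z\subset Z'$
and a deformation of $X$ over $Z'$, every way of inducing its restriction to
$Z$ from $\xX$ extends to $Z'$. Versality is an open condition
\cite{Bin,Fle}. We always take the representative $K$ so small that the
family is versal at every $t\in K$. Then $(K,t)$ has the singularity type of
$\Def(X_t)$.

We also need Artin's theorem \cite[Theorem~7.3]{Art2}, that analytification
is an equivalence between proper algebraic spaces over $\cc$ and compact
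Moishezon spaces. Here a space is Moishezon if the irreducible components of
its reduction are.

\begin{prop}\label{moish}
If $X$ is a compact Moishezon space, then $\Def(X)$ has the extension
property.
\end{prop}
\begin{pf}
Let $R=\widehat\O_{K,0}$ and $A=R/\fm^N$. The restriction of $\xX$ to $\spec
A$ is Moishezon. So it is the analytification of a proper flat algebraic
space $X_A$ over $A$.

Let $\del$ be a derivation of $\cc$. Let $A'$ be the ring
$A[\epsilon]/(\epsilon^2)$, made into a $\cc$-algebra by
$$c\longmapsto c+\del(c)\,\epsilon\,.$$
It is a local Artin $\cc$-algebra, and the projection $A'\to A$ is a
homomorphism of $\cc$-algebras. The inclusion $A\to A'$ is only a ring
homomorphism, but this is enough to form the base change $X_A\otimes_AA'$.
This is a proper flat algebraic space over $A'$, which restricts to $X_A$
over $A$. Its analytification, with respect to the $\cc$-algebra structure
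of $A'$, is therefore a deformation of $X$ extending the given one over $A$.

By versality, $R\to A$ lifts to a homomorphism of $\cc$-algebras $R\to A'$.
The coefficient of $\epsilon$ in this lift is a derivation $R\to A$
extending $\del$. As $N$ is arbitrary, we conclude by Lemma~\ref{extend}.
\end{pf}

\subsection{Vakil's question}

\begin{them}\label{thmA}
Let $X$ be a compact Moishezon space. Let $K'$ be either $\Def(X)$, or a
non-empty union of irreducible components of\/ $\Def(X)$ with the reduced
structure. If $K'$ is algebraic, then it is of finite type over $\zz$.
\end{them}
\begin{pf}
A derivation of a noetherian $\qq$-algebra preserves every minimal prime
ideal~\cite{Sei}. So $K'$ has the extension property, by
Proposition~\ref{moish}. Now use Proposition~\ref{descend}.
\end{pf}

\begin{cor}\label{nopi}
Let $\lambda$ be transcendental. Then $K'$ does not have the singularity
type $xy(y-x)(y-\lambda x)=0$.
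\end{cor}
\begin{pf}
We have just seen that $K'$ has the extension property. By
Example~\ref{fourlines}, this singularity type does not.
\end{pf}

\begin{cor}
For an algebraic germ, the following are equivalent:

(i) it is of finite type over $\zz$,

(ii) it has the singularity type of\/ $\Def(X)$, for a projective manifold
$X$,

(iii) it has the singularity type of\/ $\Def(X)$, for a compact Moishezon
space $X$.
\end{cor}
\begin{pf}
That (i) implies (ii) is Vakil's Main Theorem~\cite{Vak}, which provides a
smooth surface with very ample canonical bundle. Clearly (ii) implies (iii).
That (iii) implies (i) follows from Theorem~\ref{thmA} and
Lemma~\ref{smoothfactor}.
\end{pf}

\begin{them}\label{thmB}
Let $X$ be a compact complex manifold with Kuranishi family $\xX\to K$. If
$X_t$ is Moishezon for every singular point $t$ of $K$, then $\Def(X)$ is of
finite type over $\zz$.
\end{them}
\begin{pf}
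The extension property holds trivially at the smooth points of $K$, and by
Proposition~\ref{moish} at all others. Apply Proposition~\ref{nearby}.
\end{pf}

\section{Maximal Albanese dimension}\label{sec.alb}

\subsection{Vector extensions of tori}

Let $T$ be a complex torus and $Z\subset T$ an irreducible closed analytic
subset.

\begin{defn}
We denote by $T'(Z)$ the smallest subtorus of $T$ which has a translate
containing $Z$. We denote by $T''(Z)$ the smallest subtorus of $T'(Z)$ such
that $T'(Z)/T''(Z)$ is an abelian variety.
\end{defn}

A {\em vector extension} of $T$ is an extension $E$ of $T$ by a vector
space, as commutative complex Lie groups. The maximal compact subgroup of
$E$ maps bijectively onto $T$. So the real Lie group $T$ acts on $E$ by
translations. Choosing a basis of the vector space, we write
$E=E_1\times_T\ldots\times_TE_m$, where each $E_i$ is a principal
$\cc$-bundle over $T$. Adding a section at infinity to $E_i$ gives a
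$\pp^1$-bundle $\ol E_i$. The action of $T$ extends to
$$\ol E=\ol E_1\times_T\ldots\times_T\ol E_m\,.$$

We need Ueno's theorem \cite[Theorem~10.9]{Uen}: every irreducible closed
analytic subset of a complex torus is invariant under a subtorus, the
quotient by which is a projective variety.

\begin{lem}\label{invariant}
Let $W\subset\ol E\times(\pp^1)^N$ be an irreducible closed analytic subset,
with image $Z$ in $T$. Then $W$ is invariant under $T''(Z)$.
\end{lem}
\begin{pf}
We use induction on $m$, for all $N$ at once.

Let $m=0$. Choose a double cover $C\to\pp^1$ by an elliptic curve, and an
irreducible component $\widetilde W\subset T\times C^N$ of the preimage of
$W$, which maps onto $W$. Let $G\subset T\times C^N$ be a subtorus
preserving $\widetilde W$, with $\widetilde W/G$ projective. Let $G_1$ be
the identity component of $G\cap T$. It preserves $W$ and $Z$. The map
$\widetilde W/G_1\to(\widetilde W/G)\times C^N$ is finite. So $\widetilde
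W/G_1$ is Moishezon, and hence so are $Z/G_1$ and the torus $T'(Z)/G_1$
generated by its differences. A Moishezon torus is an abelian variety. Thus
$T''(Z)\subset G_1$.

Let $m>0$, and let $W'$ be the image of $W$ under the projection which omits
$\ol E_m$. By induction, $W'$ is invariant under $T''(Z)$. So is every
meromorphic function on $W'$, as we see by considering its graph. Now $W$
lies in a $\pp^1$-bundle over $W'$. If it is the whole bundle or the section
at infinity, we are done. Otherwise, the general fiber of $W\to W'$ is a
finite subset of an affine line, and its barycenter defines a meromorphic
section $s$ of $E_m$ over $W'$.

For $\tau\in T''(Z)$, the difference $c_\tau=\tau^{-1}s\tau-s$ is a
meromorphic function on $W'$. Since such functions are invariant, we have
$c_{\tau+\tau'}=c_\tau+c_{\tau'}$. So $c_\tau=0$ if $\tau$ has finite order.
These elements are dense, and therefore $s$ is invariant. Subtracting $s$
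trivializes the $\pp^1$-bundle equivariantly over a dense Zariski open
subset of $W'$. The strict transform of $W$ in $W'\times\pp^1$ is invariant
by induction, and so $W$ is invariant, too.
\end{pf}

\subsection{Lifting translations}

Let $X$ be a compact K\"ahler manifold of dimension $d$. Assume that it has
maximal Albanese dimension, i.e., that its Albanese map is generically
finite onto its image. Let $\pi:\xX\to K$ be the Kuranishi family. We shrink
$K$ so that it is connected, $\pi$ is topologically trivial, and all fibers
are K\"ahler of maximal Albanese dimension. Put
$$\Lambda=H_1(X,\zz)/\text{torsion}\,,\qquad V=\Lambda\otimes\qq\,.$$

As the fibers are K\"ahler, the relative Hodge spectral sequence degenerates
and its terms are locally free and commute with base change, even if $K$ is
not reduced (by the argument of \cite[Th\'eor\`eme~5.5]{Del}). So we may
choose closed relative 1-forms $\omega_1,\ldots,\omega_g$ which restrict to
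a basis of $H^0(X_t,\Omega^1)$, for every $t\in K$. Their periods define an
$\rr$-linear map
$$\per:V_\rr\longrightarrow\O(K)^g\,.$$
Its value $\per_t:V_\rr\to\cc^g$ at $t$ is bijective and defines a complex
structure $J_t$ on $V_\rr$. The Albanese torus of $X_t$ is
$T_t=(V_\rr,J_t)/\Lambda$.

The sheaf map $\omega=(\omega_i):T_{\xX/K}\to\O_\xX^g$ is injective on every
fiber. Hence we have an exact sequence
\begin{equation}\label{normal}
0\longrightarrow T_{\xX/K}\stackrel{\omega}{\longrightarrow}\O_\xX^g
\longrightarrow\nN\longrightarrow0\,,
\end{equation}
with $\nN$ flat over $K$.

\begin{defn}
A vector $v\in V_\rr$ {\bf lifts} at the point $x\in\xX$ if
$\per(v)=\omega(\theta)$, for a germ $\theta$ of a section of $T_{\xX/K}$ at
$x$. This germ is then unique.
\end{defn}

Fix $t\in K$ and an Albanese map $\alpha:X_t\to T_t$. Let $D_0=X_t$, and let
$D_1,\ldots,D_l$ be the prime divisors of $X_t$ along which $d\alpha$ is not
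injective. Let
\begin{equation}\label{flags}
V''_j\subset V'_j\subset V\,,\qquad j=0,\ldots,l\,,
\end{equation}
be the first rational homology groups of the subtori $T''(\alpha D_j)\subset
T'(\alpha D_j)$ of $T_t$.

\begin{prop}\label{lift}
Let $x\in X_t$ and $v\in V_\rr$. Assume that $v\in V''_{j,\rr}$, for all $j$
such that $x\in D_j$. Then $v$ lifts at $x$.
\end{prop}
\begin{pf}
Let $A$ be a local Artin quotient of $\O_{K,t}$. Let $X_A$ and $\nN_A$ be
the restrictions of $\xX$ and $\nN$ to $\spec A$, and let $s$ be the section
of $\nN_A$ defined by $\per(v)$. By Krull's intersection theorem, it
suffices to show that the germ $s_x$ vanishes, for every $A$.

The space $X_A$ is Cohen--Macaulay. By (\ref{normal}), the sheaf $\nN_A$ has
projective dimension at most one, and it is locally free wherever $d\alpha$
is injective. By the Auslander--Buchsbaum formula, its associated
subvarieties are among $D_0,\ldots,D_l$. In particular, the support of $s$
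is a union of some of the $D_j$. So we only have to prove:

\smallskip
{\em If $D=D_j$ and $v\in V''_{j,\rr}$, then the support of $s$ does not
contain $D$.}
\smallskip

Fix $e\geq2$, and put $B=A[y_1,\ldots,y_d]/(y)^e$. Let $Y$ be the set of
$A$-morphisms $\sigma:\spec B\to X_A$, and $\rho:Y\to X_t$ the map which
sends $\sigma$ to its image point. Relative coordinates $z_1,\ldots,z_d$ on
$X_A$, over an open set $U\subset X_t$, identify $\rho^{-1}U$ with the open
subset $U\times\fm_B^d$ of $B^d$. Thus $Y$ is a complex manifold, whose
tangent space at $\sigma$ is $\sigma^\ast T_{X_A/A}$. The subset
$Y_D=\rho^{-1}D$ is irreducible.

The group $E=B^g/\per(\Lambda)$ is a vector extension of $T_t$, on which the
one-parameter subgroup $\rr v$ acts by translation in the direction
$\per(v)$. By the relative Poincar\'e lemma, $\omega=d\phi$ on $X_A$, where
$\phi$ is a multi-valued function whose branches differ by elements of
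$\per(\Lambda)$. We obtain a holomorphic map
$$\beta:Y\longrightarrow E\,,\qquad\sigma\longmapsto\sigma^\ast\phi\,,$$
which covers $\alpha$, for a suitable constant of integration. Its
differential at $\sigma$ is $\sigma^\ast\omega$.

Next we compactify. Choose $N$ with $\fm_B^N=0$. The spaces
$\Hom_\cc(\O_{X_A,p}/\fm_p^N,B)$, for $p\in X_t$, form a holomorphic vector
bundle on $X_t$. In it, $Y$ is the set of homomorphisms of $A$-algebras, and
so $Y$ is defined by equations which are polynomial along the fibers. In
local trivializations, $\beta$ is linear along the fibers. Therefore, the
closure of $Y_D$ in the projective completion of this bundle is a compact
irreducible variety, to which $\beta$ extends as a meromorphic map into $\ol
E$. Its image $W\subset\ol E$ is an irreducible closed analytic subset,
which projects onto $\alpha D$.

By Lemma~\ref{invariant}, $W$ is invariant under $T''(\alpha D)$. So
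$\per(v)$ is tangent to $W$ at every smooth point of $W\cap E$. For $\sigma$
in a dense open subset of $Y_D$, the point $\beta(\sigma)$ is such a smooth
point, and $d\beta$ maps the tangent space of $Y_D$ onto that of $W$. Then
$\per(v)$ lies in the image of $\sigma^\ast\omega$, which means that
$\sigma^\ast s=0$.

Passing to a smaller dense open subset, we may assume that the matrix
$\del(\sigma^\ast z_a)/\del y_b$ is invertible at the origin. Then
$\sigma^\ast:\O_{X_A,p}\to B$, where $p=\rho(\sigma)$, is surjective with
kernel contained in $\fm_p^e$. As $\rho$ is open, we conclude that
$s_p\in\fm_p^e\nN_{A,p}$, for all $p$ in a dense open subset of $D$. By
Baire's theorem, there is a point $p\in D$ at which this holds for all $e$.
At this point, $s_p=0$.
\end{pf}

\subsection{Vector fields on the Kuranishi space}

We keep the point $t$ fixed. The subspaces (\ref{flags}) define a
$\qq$-algebra and a two-sided ideal in it:
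\begin{equation}\label{algebras}
\begin{split}
\fa&=\{\xi\in\End V\mid\text{$\xi V'_j\subset V'_j$ and $\xi V''_j\subset
V''_j$, for all $j$}\}\,,\\
\fn&=\{\xi\in\End V\mid\text{$\xi V'_j\subset V''_j$, for all $j$}\}\,.
\end{split}
\end{equation}

\begin{prop}\label{flow}
For every $w\in1+\fn_\rr$ sufficiently close to $1$, there exists $t'\in K$
such that $J_{t'}=wJ_tw^{-1}$ and the germs $(K,t')$ and $(K,t)$ are
isomorphic.
\end{prop}
\begin{pf}
For every $p\in T_t$, choose a small ball $U_p$ around $p$, and let
$\ell_p:U_p\to V_\rr$ be the local inverse of $v\mapsto p+v$ which vanishes
at $p$. We take $U_p$ so small that
$$\ell_p(U_p\cap\alpha D_j)\subset V'_{j,\rr}\,,\qquad\text{for all $j$.}$$
This is possible, because either $p\notin\alpha D_j$, or $\alpha D_j\subset
p+T'(\alpha D_j)$. The functions $\ell_p-\ell_q$ are locally constant. They
form a cocycle, whose class in $H^1(T_t,V_\rr)=\End V_\rr$ is $\pm1$.

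Let $\xi\in\fn_\rr$, and put $c_{pq}=\xi(\ell_p-\ell_q)$. If $x\in D_j$ and
$\alpha(x)\in U_p\cap U_q$, then $c_{pq}(\alpha(x))\in V''_{j,\rr}$. So by
Proposition~\ref{lift}, $c_{pq}$ lifts at every point of
$\alpha^{-1}(U_p\cap U_q)$. By uniqueness, the lifts form a cocycle in the
sheaf-theoretic restriction of $T_{\xX/K}$ to $X_t$. Since $\pi$ is proper,
this cocycle defines a class
$$\gamma\in(R^1\pi_\ast T_{\xX/K})_t\,.$$
It describes an extension of our family from $(K,t)$ to
$(K,t)\times\spec\cc[\epsilon]/(\epsilon^2)$. By versality at $t$, it is the
Kodaira--Spencer class of a holomorphic vector field $\theta_\xi$ on a
neighbourhood of $t$ in $K$.

Consider the period map, which sends $u\in K$ to the subspace
$H^{1,0}(X_u)\subset V_\cc^\vee$. Its derivative along $\theta_\xi$ is given
by contraction with $\gamma$, see~\cite{Gri}. The contraction of $\gamma$
with $\omega_i$ is represented by the $i$-th component of the cocycle
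$\per(c_{pq})$. In other words, it is the image of $\pm[\omega_i]\circ\xi$
under $V^\vee\otimes\O_K\to R^1\pi_\ast\O_\xX$. This identity of germs holds
in a neighbourhood of $t$. There the period map carries $\theta_\xi$ to the
vector field which $\pm\xi$ induces on the Grassmannian. After adjusting the
sign, the flow of $\theta_\xi$ for a small real time $\tau$ therefore
changes the complex structure on $V_\rr$ by conjugation with
$\exp(\tau\xi)$.

These flows are local automorphisms of the complex space $K$. If
$\xi_1,\ldots,\xi_m$ is a basis of $\fn_\rr$, the products
$\exp(\tau_1\xi_1)\cdots\exp(\tau_m\xi_m)$, with all $\tau_i$ small, fill a
neighbourhood of $1$ in $1+\fn_\rr$. Composing the corresponding flows gives
the result.
\end{pf}

\subsection{Reaching an abelian variety}

A complex structure $J$ on $V_\rr$, for a finite-dimensional $\qq$-vector
space $V$, is called {\em polarizable} if the associated complex tori are
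abelian varieties. This property passes to direct sums and to rational
$J$-stable subspaces, and it is preserved by conjugation with rational
automorphisms.

\begin{lem}\label{linalg}
Let $V''_j\subset V'_j$ be finitely many pairs of subspaces of $V$, and
define $\fa$ and $\fn$ by {\rm(\ref{algebras})}. Let $J,J_0\in\fa_\rr$ be
complex structures, such that

(i) $J$ and $J_0$ are conjugate under the units of $\fa_\rr$,

(ii) $J_0$ is polarizable,

(iii) $J$ induces a polarizable complex structure on
$H=\bigoplus_jV'_j/V''_j$.

\noindent Then there exist $w\in1+\fn_\rr$, arbitrarily close to $1$, such
that $wJw^{-1}$ is polarizable.
\end{lem}
\begin{pf}
Let $\fb\subset\fa$ be the smallest $\qq$-subalgebra with $J_0\in\fb_\rr$.
The $\fb$-submodules of $V$ are the rational $J_0$-stable subspaces. By
Poincar\'e's reducibility theorem they have complements, and so $\fb$ is
semisimple. The algebra $\fa/\fn$ acts faithfully on $H$. So for the same
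reason, the image of $J$ in $(\fa/\fn)_\rr$ lies in the real span of a
semisimple $\qq$-subalgebra of $\fa/\fn$.

Let $\fr$ be the radical of $\fa$. By the Wedderburn--Malcev theorem, every
semisimple subalgebra lies in a subalgebra complementary to the radical, and
any two such complements are conjugate under $1+\fr$. Thus
$\fa=\fs\oplus\fr$, with $J_0\in\fs_\rr$. The images of $\fr$ and $\fs$ in
$\fa/\fn$ are the radical and a complement. Hence, after conjugating $\fs$
and $J_0$ by an element of $1+\fr$, we may also assume that
$J\in\fs_\rr+\fn_\rr$.

Write $\fs=\fs_1\times\fs_2$, where $\fs_2=\fs\cap\fn$, with unit elements
$e_1$ and $e_2$. Then $\fn=\fs_2\oplus(\fn\cap\fr)$. Let $J_1\in\fs_{1,\rr}$
be congruent to $J$ modulo $\fn_\rr$, and put
$$J'=J_1+e_2J_0\,.$$
This is a polarizable complex structure. Indeed, on $e_2V$ it agrees with
$J_0$. The $\fs_1$-module $e_1V$ embeds into a sum of copies of the faithful
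module $H$, and on $H$ the element $J_1$ acts as $J$.

By (i), the images of $J$ and $J_0$ under the projection
$\fa_\rr\to\fs_\rr\to\fs_{2,\rr}$ are conjugate, by a unit $b$ of
$\fs_{2,\rr}$. So $J''=(e_1+b)J'(e_1+b)^{-1}$ satisfies
$J-J''\in(\fn\cap\fr)_\rr$. The element
$$u={\textstyle\frac12}(1-JJ'')=1+{\textstyle\frac12}J(J-J'')$$
is unipotent, and $uJ''=Ju$. Thus $J=hJ'h^{-1}$, where $h=u(e_1+b)$ is an
invertible element of $1+\fn_\rr$. Approximate $h$ by $h'\in1+\fn$ and put
$w=h'h^{-1}$. Then $wJw^{-1}=h'J'h'^{-1}$ is polarizable.
\end{pf}

\begin{them}\label{thmC}
Let $X$ be a projective manifold of maximal Albanese dimension. Then
$\Def(X)$ is of finite type over $\zz$.
\end{them}
\begin{pf}
Shrink $K$ so that $1-J_tJ_0$ is invertible, for all $t\in K$. Suppose that
the theorem fails, and take $S$ as in Proposition~\ref{nearby}.

Let $L\subset V$ be a rational subspace. It is $J_t$-stable if and only if
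the $\cc$-linear map $\per_t:L_\cc\to\cc^g$ has rank at most $\frac12\dim
L$, which is a closed analytic condition on $t$. There are only countably
many $L$, and $S$ is irreducible and contains $0$. Hence we can choose $t\in
S$ such that

$\bullet$ $(K,t)$ does not have the extension property,

$\bullet$ every rational $J_t$-stable subspace of $V$ is $J_0$-stable.

\noindent The subspaces (\ref{flags}) associated to this point are
$J_t$-stable. So $J_t$ and $J_0$ both belong to $\fa_\rr$. They are
conjugate in $\fa_\rr$, because
$$(1-J_tJ_0)J_0=J_t(1-J_tJ_0)\,.$$
Since $X$ is projective, $J_0$ is polarizable. By the definition of $V''_j$,
the complex structure induced by $J_t$ on $V'_j/V''_j$ is polarizable, too.

By Lemma~\ref{linalg} and Proposition~\ref{flow}, there is a point $t'\in K$
such that $(K,t')\cong(K,t)$ and $T_{t'}$ is an abelian variety. The
manifold $X_{t'}$ is generically finite over a subvariety of $T_{t'}$, and
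hence Moishezon. By Proposition~\ref{moish}, the germ $(K,t')$ has the
extension property. This contradicts the choice of $t$.
\end{pf}

\end{document}
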